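\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,latexsym}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{teo}{Theorem}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newenvironment{pf}{\noindent\emph{Proof:}\ }{\begin{flushright}$\Box$\end{flushright}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}

\title{Complete Ionization of Three Dimensional Finite-range Potentials by Time-dependent Electric Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A quantum particle in three dimensions is bound by a potential $V$ and driven by a homogeneous electric field; equivalently, the potential is carried along a bounded path. We allow any real, square integrable $V$ with compact support and make no spectral assumption. We prove that every non-zero finite sum of sinusoidal fields, whatever its amplitudes, frequencies and polarizations, ionizes all states completely, with decay at the free rate $t^{-3/2}$. Periodicity plays no role: the result holds for every band-limited path which does not come to rest. It also holds for Lipschitz paths of arbitrary shape which do not come to rest, if $V$ is central or if the excursions are large compared with the range of $V$. When $V$ has a bound state, the condition that the path does not come to rest is necessary for uniform decay.
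\end{abstract}

\section{Introduction}

In the dipole approximation, an electron bound by a potential $V$ and exposed to a laser field $\mathcal{E}(t)$ is described by the Hamiltonian
\begin{equation}\label{Stark}
-\Delta+V(y)+\mathcal{E}(t)\cdot y ,\qquad y\in\R^3 .
\end{equation}
Our question is whether the field eventually removes the electron with probability one. One may ask that the survival probability of a bound state tend to zero or, more strongly, that every state leave every bounded region. For a periodic field the second property requires the absence of Floquet bound states. We shall obtain both properties, together with a rate of decay.

For weak fields and analytic potentials, perturbation theory turns the bound states into resonances \cite{Ya82}. For fields of arbitrary size there is a well developed spectral theory \cite{MS}, and there are decay and Strichartz estimates on the complement of the Floquet bound states, under suitable hypotheses on resonances \cite{GJY,Go}. These results do not decide whether such bound states exist. They can exist: some periodic modulations of a one dimensional point interaction fail to ionize \cite{CCLR}.

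Non-perturbative proofs of ionization have therefore been sought in special models. Point interactions with periodic strength are treated, under a genericity condition, in \cite{CCLR} in one dimension, by Correggi, Dell'Antonio, Figari and Mantile \cite{CDFM} in three dimensions, and in \cite{BCT} in two. The paper \cite{CDFM}, which is our starting point, obtains the rate $t^{-3/2}$ and ends by proposing the study of moving sources. Certain monochromatic forcings with compact support in space are treated in \cite{CCL,CLT}. For the dipole coupling (\ref{Stark}) the closest result is due to Costin, Lebowitz and Stucchio \cite{CLS}: a one dimensional $\delta$ well is ionized by every non-zero trigonometric polynomial field of zero mean. They point out that results for large fields are lacking even for short range potentials. Finally, random motions of a potential destroy its bound states \cite{Pi,BS2}, whereas paths which are small in $\dot H^{1/2}\cap C$ do not \cite{BS1}.

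Here we consider all real $V\in L^2(\R^3)$ with compact support. There is no condition of sign, size, smoothness or symmetry, and Coulomb singularities are allowed. The field is $\mathcal{E}=\ddot a/2$, where $a$ is a bounded path which does not come to rest and need not be periodic. We prove complete ionization, with decay $t^{-3/2}$, in three cases:
\begin{enumerate}
\item[I.] for every $V$ and a class of analytic paths, which covers all finite sums of sinusoids and all band-limited paths (Theorem \ref{CaseI} and Corollary \ref{Laser});
\item[II.] for every $V$ and paths of arbitrary shape, whose excursions exceed an absolute multiple of the range of $V$ (Theorem \ref{CaseII});
\item[III.] for every path and a dense class of potentials, which contains the central ones (Theorem \ref{CaseIII}).
\end{enumerate}

The obstruction to ionization is a solution which emits no radiation. To such a solution we attach a holomorphic function $G(\theta,s)$ of a complex time $\theta$ and a complex momentum $s$. Its exponential growth in $s$ records the position of the potential at time $\theta$. We show that this growth is incompatible with the motion of the potential unless $G=0$, and that $G=0$ forces the solution to vanish.

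Several ingredients are borrowed. The use of a reality identity to eliminate the open channels is found in \cite{CCLR,CDFM}, and the continuation to complex times in \cite{CLS}. Complex momenta and the associated Green function come from inverse scattering \cite{Fa,SU}, as does the idea of locating a source from its far field \cite{KS}. The reduction in Section 3.1 uses limit operators \cite{RRS} and a localization argument of Sj\"ostrand \cite{Sj}.

\section{The model}

We work on $L^2(\R^3)$ with the Hamiltonian
\begin{equation}\label{Ham}
H(t)=-\Delta+V(x-a(t)).
\end{equation}
If $a$ is twice differentiable and $\Psi_t$ evolves according to (\ref{Ham}), then
\[
\exp\Big(-\frac i2\,\dot a(t)\cdot y-\frac i4\int_0^t\dot a(r)^2dr\Big)\,\Psi_t(y+a(t))
\]
evolves according to (\ref{Stark}) with $\mathcal{E}=\ddot a/2$. This transformation preserves all $L^p$ norms. A continuous periodic field of zero mean corresponds to a periodic path. We always assume:
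\begin{enumerate}
\item[1.] $V\in L^2(\R^3)$ is real and vanishes outside the ball $B=\{|y|\le R\}$;
\item[2.] $a:\R\to\R^3$ is bounded and Lipschitz continuous.
\end{enumerate}
Let $\Omega(a)$ be the set of \emph{limit paths}, i.e.\ of locally uniform limits of $a(\cdot+t_n)$ with $t_n\to+\infty$. It is compact, by the Arzel\`a--Ascoli theorem. We say that $a$ \emph{does not come to rest} if
\begin{enumerate}
\item[3.] no element of $\Omega(a)$ is constant.
\end{enumerate}
Equivalently, for some $L$ the diameter of $a([t,t+L])$ stays away from zero as $t\to+\infty$. Every non-constant almost periodic path has this property.

For any real $V\in L^2$ there is a unique strongly continuous unitary propagator $U(t,t_0)$ such that $\Psi_t=U(t,t_0)\Psi$ satisfies
\begin{equation}\label{Duh}
\Psi_t=e^{i(t-t_0)\Delta}\Psi-i\int_{t_0}^t e^{i(t-r)\Delta}\,V(\cdot-a(r))\Psi_r\,dr
\end{equation}
and has norm at most $C\|\Psi\|_2$ in $L^{8/3}([j,j+1];L^4)$ for every $j$ (see \cite{Ya87}). We say that the system \emph{ionizes at the free rate} if the following two statements hold.
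\begin{enumerate}
\item[(a)] With $\langle t\rangle=1+|t|$, for all $t\ge t_0\ge0$,
\begin{equation}\label{Decay}
\|U(t,t_0)\Psi\|_{L^2+L^\infty}\le C\,\langle t-t_0\rangle^{-3/2}\,\|\Psi\|_{L^1\cap L^2}.
\end{equation}
\item[(b)] The limit $\Psi_+=\lim_{t\to+\infty}e^{-it\Delta}U(t,0)\Psi$ exists for every $\Psi\in L^2$, and the map $\Psi\mapsto\Psi_+$ is unitary.
\end{enumerate}
By (a), the survival amplitude of a negative energy bound state is $O(t^{-3/2})$. By (b), for every state the probability of finding the particle in a bounded region tends to zero, with no time average. If $a$ has period $2\pi/\omega$, (b) also shows that $U(2\pi/\omega,0)$ is unitarily equivalent to $e^{2\pi i\Delta/\omega}$, so that its spectrum is purely absolutely continuous.

\begin{pro}\label{Nec}
If $-\Delta+V$ has an eigenvalue, (\ref{Decay}) implies condition 3.
\end{pro}

\begin{pf}
Suppose that $a(\cdot+t_n)$ tends to a constant $c$, and put $H_c=-\Delta+V(\cdot-c)$. The translated potentials converge in $L^2$, locally uniformly in time. Duhamel's formula and the $L^{8/3}L^4$ bound give $U(t_n+t,t_n)\to e^{-itH_c}$. Hence (\ref{Decay}) implies $(\Phi,e^{-itH_c}\Psi)\to0$ as $t\to\infty$ for $\Phi,\Psi\in L^1\cap L^2$, and by density for all $\Phi,\Psi\in L^2$. This fails for an eigenvector.
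\end{pf}

We now write (\ref{Duh}) as a Volterra equation in the frame of the potential. Put
\[
Y=L^4+L^\infty,\qquad Z=L^1\cap L^{4/3},\qquad \kappa(t)=\min(|t|^{-3/4},|t|^{-3/2}).
\]
The free dispersive estimates and H\"older's inequality give
\begin{equation}\label{Disp}
\|e^{it\Delta}\|_{Z\to Y}\le C\kappa(t),\qquad \|Vu\|_Z\le C\|V\|_{L^1\cap L^2}\|u\|_Y .
\end{equation}
Since $L^6\subset Y$ and $Z\subset L^{6/5}$, the $L^2_tL^6_x$ Strichartz estimate \cite{KT} and its dual give
\begin{equation}\label{Str}
\|e^{it\Delta}\Psi\|_{L^2(\R;Y)}\le C\|\Psi\|_2,\qquad \Big\|\int e^{-it\Delta}F(t)\,dt\Big\|_2\le C\|F\|_{L^2(\R;Z)} .
\end{equation}
Let $|u|_j$ be the norm of $u(t,y)$ in $L^2([j,j+1];Y)$, and let $X^p$ be the space of functions with $\{|u|_j\}\in\ell^p(\mathbb{Z})$. We denote by $X^p_B$ the subspace of functions vanishing for $y\notin B$. On it the norm of $Y$ may be replaced by that of $L^4(B)$. We shall often use the sequence $w_j=\langle j\rangle^{-3/2}$, which satisfies $w*w\le Cw$.

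For a path $b$, let $K_b(t,r)$ be the operator with kernel
\begin{equation}\label{Kernel}
(4\pi i(t-r))^{-3/2}\exp\Big(\frac{i\,(y-y'+b(t)-b(r))^2}{4(t-r)}\Big)\,V(y'),
\end{equation}
and define
\[
T_bu(t)=\int_{-\infty}^tK_b(t,r)u(r)\,dr,\qquad \mathcal{R}_bu(t)=\int_\R K_b(t,r)u(r)\,dr .
\]
By (\ref{Disp}) these operators are bounded on every $X^p$, and $|T_bu|\le C\,w*|u|$. Let $T_b^\delta$, $\mathcal{R}^\delta_b$ be obtained by inserting a smooth cutoff in $|t-r|$, equal to one on $[\delta,1/\delta]$ and compactly supported in $(0,\infty)$. Uniformly in $b$,
\begin{equation}\label{Trunc}
\|T_b-T_b^\delta\|+\|\mathcal{R}_b-\mathcal{R}_b^\delta\|\le C\delta^{1/4}.
\end{equation}
The function $u(t)=1_{\{t\ge t_0\}}\Psi_t(\cdot+a(t))$ belongs to $X^\infty$, and (\ref{Duh}) becomes
\begin{equation}\label{Volt}
u+iT_au=f,\qquad f(t)=1_{\{t\ge t_0\}}\big(e^{i(t-t_0)\Delta}\Psi\big)(\cdot+a(t)).
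\end{equation}
We write $P_b=1+i\,1_BT_b$ for the corresponding operator on $X^p_B$.

\begin{pro}\label{Uniq}
If $u\in X_B^\infty$ vanishes near $t=-\infty$ and $P_bu=0$, then $u=0$.
\end{pro}

\begin{pf}
On a time interval of length $\delta$ the operator $T_b$ has norm at most $C\delta^{1/4}$. Hence $u$ vanishes on successive intervals of a fixed length.
\end{pf}

The function $\mathcal{R}_bu$ is the free wave radiated by the source $Vu$. We therefore call $u\in X^\infty_B$ a \emph{non-radiating solution} for the path $b$ if
\begin{equation}\label{NR}
P_bu=0,\qquad \mathcal{R}_bu=0 .
\end{equation}
The next section collects the facts about these solutions which are common to the three cases.

\section{Non-radiating solutions}

\subsection{A criterion for complete ionization}

\begin{lem}\label{Loc}
Let $p\in\{2,\infty\}$, and let $Q$ be either $P_a$ or the pair $(P_a,\mathcal{R}_a)$. Suppose that $\|u\|_{X^p}\le C\|Qu\|_{X^p}$ for all $u\in X^p_B$ with compact support in $\{t\ge0\}$. Then $|u|\le C'\,w*|Qu|$ for all $u\in X^\infty_B$ supported in $\{t\ge0\}$.
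\end{lem}

\begin{pf}
The functions $\chi_j(t)=\max(0,1-|t/L-j|)$ form a partition of unity. The sequences $c_j=\|\chi_ju\|_{X^p}$ and $d_j=\|\chi_jQu\|_{X^p}$ are bounded, and
\[
c_j\le Cd_j+C\sum_m\big\|[Q,\chi_j]\chi_mu\big\|_{X^p}.
\]
The kernel of the commutator has norm at most $C\kappa(t-r)|\chi_j(t)-\chi_j(r)|$. For $|j-m|\le3$ we use
\[
\int\kappa(t)\min(1,|t|/L)\,dt\le CL^{-1/2}.
\]
For $|j-m|>3$, only the values of $|t-r|/L$ within distance $2$ of $|j-m|$ contribute, and the integral of $\kappa$ over them is at most $CL^{-1/2}w_{j-m}$. Therefore
\[
c\le Cd+CL^{-1/2}\,w*c ,
\]
with $C$ independent of $L$. We fix $L$ large and iterate. Since $c$ is bounded and $w*w\le Cw$, we obtain $c\le C\,w*d$. Returning to unit intervals only changes the constant.
\end{pf}

\begin{teo}\label{Crit}
Suppose that for every $b\in\Omega(a)$ the only non-radiating solution is zero. Then the system ionizes at the free rate. The same is true for every real potential $V'$ sufficiently close to $V$ in $L^1\cap L^2$.
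\end{teo}

\begin{pf}
\emph{Step 1.} We claim that, for $u\in X^\infty_B$ supported in $\{t\ge0\}$,
\begin{equation}\label{Low}
\|u\|_{X^\infty}\le C\big(\|P_au\|_{X^\infty}+\|\mathcal{R}_au\|_{X^\infty}\big).
\end{equation}
Otherwise there are such functions $u_n$, of norm one, with $P_au_n\to0$ and $\mathcal{R}_au_n\to0$. Choose $j_n\ge0$ with $|u_n|_{j_n}\ge1/2$, and put $v_n=u_n(\cdot+j_n)$, $a_n=a(\cdot+j_n)$. Along a subsequence, $j_n$ is constant or tends to infinity, $a_n\to b$ locally uniformly, and $v_n$ tends weakly in $L^2_{\rm loc}(\R;L^4(B))$ to some $v\in X^\infty_B$.

The truncated kernels are $V(y')$ times bounded continuous functions which converge locally uniformly. Hence $T^\delta_{a_n}v_n\to T_b^\delta v$ pointwise and boundedly. By (\ref{Trunc}), $T_{a_n}v_n\to T_bv$ strongly in $L^2_{\rm loc}(\R;L^4_{\rm loc})$, and the same holds for $\mathcal{R}$. Since $P_{a_n}v_n\to0$, the convergence $v_n\to v$ is locally strong. Thus $v$ is a non-zero solution of (\ref{NR}). This contradicts Proposition \ref{Uniq} if $j_n$ is constant, and the hypothesis if $j_n\to\infty$.

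\emph{Step 2.} Let $u\in X^2_B$ have compact support in $\{t\ge0\}$. By Lemma \ref{Loc} and Young's inequality, (\ref{Low}) holds with $X^2$ in place of $X^\infty$. Put
\[
\Phi=\int e^{-it\Delta}\big[(Vu(t))(\cdot-a(t))\big]dt .
\]
Then $\mathcal{R}_au(t)=(e^{it\Delta}\Phi)(\cdot+a(t))$, so that $\|\mathcal{R}_au\|_{X^2}\le C\|\Phi\|_2$ by (\ref{Str}). Since $V$ is real,
\[
\|\Phi\|_2^2=2\,\Re\int(Vu,T_au)\,dt=2\,\Im\int(Vu,P_au)\,dt\le C\|u\|_{X^2}\|P_au\|_{X^2}.
\]
It follows that $\|u\|_{X^2}\le C\|P_au\|_{X^2}$. A second application of Lemma \ref{Loc} gives $|u|\le C\,w*|P_au|$ for all $u\in X^\infty_B$ supported in $\{t\ge0\}$. Since $T_au=T_a(1_Bu)$, we obtain
\begin{equation}\label{Env}
|u|\le C\,w*|u+iT_au|
\end{equation}
for all $u\in X^\infty$ supported in $\{t\ge0\}$. Replacing $V$ by $V'$ in $T_a$ adds to the right hand side at most $C\|V'-V\|_{L^1\cap L^2}\,w*|u|$. If $V'-V$ is small, this term is removed by iteration. Thus (\ref{Env}) also holds for $V'$, and the last step applies to both potentials.

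\emph{Step 3.} We apply (\ref{Env}) to (\ref{Volt}), and write $\mu(t)=V(\cdot-a(t))\Psi_t$. If $\|\Psi\|_{L^1\cap L^2}=1$, then $|f|_j\le C\langle j-t_0\rangle^{-3/2}$, and so
\[
\|\mu\|_{L^2([j,j+1];Z)}\le C\langle j-t_0\rangle^{-3/2}.
\]
For $t\ge t_0+1$, we estimate the part $r\ge t-1$ of the integral in (\ref{Duh}) in $L^2$, by (\ref{Str}). We estimate the remaining terms in $L^\infty$, by the free decay. This gives (\ref{Decay}), which for $t\le t_0+1$ follows from unitarity.

If only $\Psi\in L^2$, then $f\in X^2$ and hence $\mu\in L^2(\R^+;Z)$. By (\ref{Duh}) and (\ref{Str}), the limit $\Psi_+$ exists. The strong limit of $U(0,t)e^{it\Delta}$ exists by Cook's argument, because $\|V(\cdot-a(t))e^{it\Delta}\Phi\|_2=O(t^{-3/2})$ for Schwartz functions $\Phi$. The two limits are mutually inverse isometries, which proves (b).
\end{pf}

\subsection{Behavior at complex momenta}

From now on $b$ is a bounded Lipschitz path and $u$ is a non-radiating solution for $b$. We set
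\[
\mu(t,x)=(Vu)(t,x-b(t)),\qquad \psi(t)=-i\int_{-\infty}^te^{i(t-r)\Delta}\mu(r)\,dr .
\]
The source $\mu$ is supported in $|x|\le S:=R+\sup|b|$, and $\|\mu(t)\|_1$ is uniformly locally integrable. Moreover $\psi\in X^\infty$, and $P_bu=0$ says that $u(t,y)=\psi(t,y+b(t))$ on $B$. In particular $\mu=V(\cdot-b)\psi$.

On $\C^3$ the dot product is bilinear, $k^2=k\cdot k$, and $|k|$ is the Hermitian length. A \emph{frame} is a pair
\[
\zeta=\frac{e+ie'}{\sqrt2},\qquad \eta=\frac{e-ie'}{\sqrt2},
\]
with $e,e'$ orthonormal in $\R^3$. Thus $\zeta^2=\eta^2=0$ and $\zeta\cdot\eta=1$, and the frames are parametrized by $SO(3)$. For $s\ne0$ the vector
\begin{equation}\label{Mom}
k=s\zeta+\frac{E}{2s}\,\eta
\end{equation}
satisfies $k^2=E$. Given $k\in\C^3\setminus\{0\}$, choose a plane containing $\Re k$ and $\Im k$. One of its two orientations gives a representation (\ref{Mom}) with $|s|\ge|k|/\sqrt2$. The other gives a frame with $|\zeta\cdot k|\ge|k|/\sqrt2$.

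The advantage of (\ref{Mom}) is that the plane wave factorizes:
\[
e^{iEt-ik\cdot x}=e^{-is\zeta\cdot x}\,e^{iE\sigma},\qquad \sigma=\sigma(t,x)=t-\frac{\eta\cdot x}{2s}.
\]
Superposing energies we obtain an arbitrary profile in $\sigma$, and for large $s$ the variable $\sigma$ is close to the time. Indeed, on the support of $\mu$,
\[
|\sigma-t|\le\delta_s/2,\qquad \delta_s:=S/|s| .
\]
Accordingly we define
\begin{equation}\label{Lam}
\Lambda_s(p)=\int\!\!\int\mu(t,x)\,e^{-is\zeta\cdot x}\,p(\sigma(t,x))\,dx\,dt .
\end{equation}

\begin{lem}\label{Ann}
If $p$ is holomorphic and $O(\langle\sigma\rangle^{-2})$ in the half plane $\Im\sigma>-\delta_s$, then $\Lambda_s(p)=0$.
\end{lem}

\begin{pf}
The equation $\mathcal{R}_bu=0$ gives $\int\!\!\int\mu\,e^{-it\Delta}\Phi\,dx\,dt=0$ for every Schwartz function $\Phi$. Take the Fourier transform of $\Phi$ to be the product of a radial and an angular function. Since the angular factor is arbitrary,
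\begin{equation}\label{Shell}
\int\!\!\int\mu(t,x)\Big[\int g(E)\,e^{iEt-i\sqrt E\,\nu\cdot x}dE\Big]dx\,dt=0
\end{equation}
for all $g\in C_0^\infty(0,\infty)$ and all real unit vectors $\nu$. Put $\nu=(z\zeta+z^{-1}\eta)/\sqrt2$ and expand
\[
e^{-i\sqrt E\,\nu\cdot x}=\sum_{m\in\mathbb{Z}}z^mJ_m(E,x).
\]
Since (\ref{Shell}) holds for $|z|=1$, it holds with each $J_m$ in place of $e^{-i\sqrt E\nu\cdot x}$. On compact subsets of $\{E>0\}\times\R^3$, the $J_m$ and their derivatives decay faster than any geometric sequence. We may therefore replace $g$ by $(s\sqrt{2/E})^mg$ in the $m$-th identity and sum. This gives $\Lambda_s(p)=0$ for $p(\sigma)=\int g(E)e^{iE\sigma}dE$.

For $p$ as in the statement, shifting the contour in its Fourier transform gives $p(\sigma)=\int_0^\infty g_0(E)e^{iE\sigma}dE$ with $|g_0(E)|\le Ce^{-3\delta_sE/4}$. Let $\phi\in C_0^\infty(0,1)$ have integral one. The convolution of $g_0$ with $\varepsilon^{-1}\phi(\cdot/\varepsilon)$ is smooth and vanishes near zero, and all its derivatives are $O(e^{-3\delta_sE/4})$. A cutoff at large $E$ can thus be removed, with convergence in the norm $\sup_{|\Im\sigma|\le\delta_s/2}\langle\sigma\rangle^2|p(\sigma)|$. Hence $\Lambda_s$ annihilates $p(\sigma)\int\phi(E)e^{i\varepsilon E\sigma}dE$. We conclude by dominated convergence as $\varepsilon\to0$.
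\end{pf}

The central object of the paper is the function
\begin{equation}\label{G}
G(\theta,s)=\Lambda_s\Big(\frac1{(\sigma+i)^2(\sigma-\theta)}\Big),\qquad |s|>2S,\quad|\Im\theta|>\delta_s .
\end{equation}
By Lemma \ref{Ann} it vanishes for $\Im\theta<-\delta_s$. On the connected domain $D=\{|s|>2S,\ \Im\theta>\delta_s\}$ it is holomorphic in both variables, and
\begin{equation}\label{Hardy}
|G(\theta,s)|\le\frac{C\,e^{S|s|}}{\Im\theta}.
\end{equation}

\begin{pro}\label{Vanish}
If $G$ vanishes on $D$ for a non-empty open set of frames, then $u=0$.
\end{pro}

\begin{pf}
\emph{Step 1.} The function $G$ is real analytic in the frame, so it vanishes for all frames. Let $p$ be entire and exponentially decaying in every horizontal strip. Cauchy's formula for $(\sigma+i)^2p(\sigma)$ expresses $\Lambda_s(p)$ as an integral of $G$ over the lines $\Im\theta=\pm1$. Hence
\begin{equation}\label{All}
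\Lambda_s(p)=0
\end{equation}
for $|s|>2S$. The left hand side is holomorphic in $s\neq0$, $\zeta$ and $\eta$. Thus (\ref{All}) holds for all $s\ne0$ and all \emph{complex frames}, i.e.\ images of a frame under $SO(3,\C)$.

\emph{Step 2.} Write $\hat\mu(r,k)=\int e^{-ik\cdot x}\mu(r,x)\,dx$ and define, for $\Im k^2\ne0$,
\begin{equation}\label{W}
W(t,k)=\begin{cases}\displaystyle -i\int_{-\infty}^te^{ik^2(r-t)}\hat\mu(r,k)\,dr,&\Im k^2<0,\\[3mm]
\displaystyle i\int_t^{\infty}e^{ik^2(r-t)}\hat\mu(r,k)\,dr,&\Im k^2>0 .\end{cases}
\end{equation}
We show that $W(t,\cdot)$ extends to an entire function and that, uniformly in $t$,
\begin{equation}\label{PW}
|W(t,k)|\le Ce^{C|\Im k|}.
\end{equation}
Let $\chi(z)=\pi^{-1/2}\int_z^{+\infty}e^{-\xi^2}d\xi$, let $\beta>0$, and write $k$ in the form (\ref{Mom}) with a complex frame. If $\Im E<0$ we apply (\ref{All}) to $p(\sigma)=e^{iE(\sigma-t)}\chi(\sqrt\beta(\sigma-t))$. If $\Im E>0$ we do the same with $\chi-1$ in place of $\chi$. In both cases
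\begin{equation}\label{Wloc}
W(t,k)=-i\int\!\!\int\mu(r,x)\,e^{-ik\cdot x+iE(r-t)}\Big[1_{\{r<t\}}-\chi\big(\sqrt\beta(\sigma(r,x)-t)\big)\Big]dx\,dr .
\end{equation}
For real $\xi$ and complex $z$ one has $\Re(\xi+z)^2\ge\xi^2/2-3|z|^2$. Hence the bracket is bounded by
\begin{equation}\label{Br}
C\exp\Big(-\frac\beta2(r-t)^2+3\beta\,|\sigma(r,x)-r|^2\Big).
\end{equation}
The right hand side of (\ref{Wloc}) is therefore holomorphic in the complex frame, in $s\ne0$ and in $E\in\C$.

The map from these parameters onto $k\in\C^3\setminus\{0\}$ is a submersion. Indeed infinitesimal rotations of $k$ fill the plane $\{k':k\cdot k'=0\}$, while $k\cdot\partial_Ek=1/2$. Using local holomorphic sections we see that $W(t,\cdot)$ extends holomorphically from the dense set $\{\Im k^2\neq0\}$ to $\C^3\setminus\{0\}$. By Hartogs' theorem it extends to $\C^3$.

For $|k|\ge1$ we now use an ordinary frame with $|s|\ge|k|/\sqrt2$, and we choose $\beta=|k|^2(1+|\Im k|)$. Then $\beta|\sigma-r|^2\le C(1+|\Im k|)$. Since $|\Im E|\le2|k||\Im k|$, also
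\[
|\Im E|\,|r-t|\le\frac\beta4(r-t)^2+4|\Im k| .
\]
Thus (\ref{Wloc}) and (\ref{Br}) give (\ref{PW}). For $|k|\le1$ it follows from the maximum principle.

\emph{Step 3.} By (\ref{W}) and continuity, for all $k$ and all $t',t$,
\begin{equation}\label{ODE}
W(t,k)-e^{ik^2(t'-t)}W(t',k)=-i\int_{t'}^te^{ik^2(r-t)}\hat\mu(r,k)\,dr .
\end{equation}
Integrate over real $k$ against $g\in C_0^\infty(\R^3)$ and let $t'\to-\infty$. By (\ref{PW}) and Cauchy's estimates, $W(t',\cdot)g$ stays in a bounded subset of $C_0^\infty$. The second term on the left is therefore $O(|t'|^{-3/2})$, and we obtain $\hat\psi(t)=W(t,\cdot)$ on $\R^3$. By the Paley--Wiener--Schwartz theorem, $\psi(t)$ has compact support, and $\hat\psi(t,k)=W(t,k)$ on $\C^3$.

\emph{Step 4.} For $\lambda>0$ put $v=e^{\lambda x_1}\psi$, so that $\hat v(t,\xi)=W(t,\xi+i\lambda e_1)$. Then (\ref{W}) reads
\begin{equation}\label{Fad}
v(t)=-i\int_\R m(t-r,-i\nabla)\big[V(\cdot-b(r))\,v(r)\big]dr ,
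\end{equation}
where
\[
m(t,\xi)=\mathrm{sgn}(t)\,1_{\{t\xi_1<0\}}\,e^{-2\lambda|t\xi_1|}\,e^{-it(\xi^2-\lambda^2)} .
\]
To justify this, restrict the integral to $|t-r|<n$. By (\ref{ODE}) and (\ref{PW}), its Fourier transform converges boundedly to $\hat v(t,\xi)$ for $\xi_1\ne0$, as $n\to\infty$.

The factor $1_{\{t\xi_1<0\}}e^{-2\lambda|t\xi_1|}$ is a Riesz projection in $x_1$ composed with a Poisson kernel, so it is uniformly bounded on $L^{4/3}$. Hence $m(t,-i\nabla)$ maps $L^{4/3}$ to $L^4$ with norm at most $C|t|^{-3/4}$. Its convolution kernel is the product of the two dimensional free kernel and of a function bounded by $\int_0^\infty e^{-2\lambda|t|\xi}d\xi$, and so is bounded by $C\lambda^{-1}t^{-2}$. Writing $1_S$ for the characteristic function of $\{|x|\le S\}$, we get from (\ref{Fad})
\[
\|1_Sv\|_{X^\infty}\le C\|V\|_2\,\|1_Sv\|_{X^\infty}\int_\R\min\big(|t|^{-3/4},\lambda^{-1}t^{-2}\big)\,dt ,
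\]
with $C$ independent of $\lambda$. The norm on the left is finite, and the integral is $O(\lambda^{-1/5})$. For large $\lambda$ we conclude that $1_S\psi=0$, and hence $u=0$.
\end{pf}

\subsection{Analyticity under time translations and rotations}

We consider two one-parameter groups $\Pi(\varphi)$ acting on $X^\infty_B$, each with an associated path $b_\varphi$ and potential $V_\varphi$:
\[
\begin{array}{lll}
\Pi(\varphi)u=u(t+\varphi,y),\quad & b_\varphi=b(\cdot+\varphi),\quad & V_\varphi=V;\\[1mm]
\Pi(\varphi)u=u(t,O_\varphi y), & b_\varphi=O_{-\varphi}\,b, & V_\varphi=V\circ O_\varphi .
\end{array}
\]
Here $O_\varphi$ is the rotation by the angle $\varphi$ about a fixed axis through the origin.

\begin{lem}\label{Reg}
Let $0<h\le\infty$. Suppose that $b_\varphi$ and $V_\varphi$ extend holomorphically to $|\Im\varphi|<h$, with values in the bounded Lipschitz functions and in $L^2(B)$ respectively, and are bounded in every narrower strip. Then $\Pi(\varphi)u$ extends holomorphically to $|\Im\varphi|<h$, with values in $X_B^\infty$, and is bounded in every narrower strip.
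\end{lem}

\begin{pf}
For real $\varphi$, the operator $T(\varphi)=\Pi(\varphi)1_BT_b\Pi(-\varphi)$ is $1_BT_b$ with $(b,V)$ replaced by $(b_\varphi,V_\varphi)$. We use this to define $T(\varphi)$ for complex $\varphi$. With $d=b_\varphi(t)-b_\varphi(r)$, the operator (\ref{Kernel}) factorizes as
\[
e^{id^2/4(t-r)}\;e^{id\cdot y/2(t-r)}\;e^{i(t-r)\Delta}\;e^{-id\cdot y/2(t-r)}\;V_\varphi .
\]
Fix $h'<h$. For $|\Im\varphi|\le h'$, both $d$ and $d/(t-r)$ are bounded, so the three exponential multipliers are bounded on $B$. The bound $C\kappa(t-r)$ on $L^4(B)$ and the estimate (\ref{Trunc}) thus hold uniformly in this strip. In particular $T(\varphi)$ is bounded there, and it is holomorphic as a uniform limit of truncated operators.

A truncated kernel is $V_\varphi(y')$ times a function which is uniformly Lipschitz in $(r,y')$. Moreover $V_\varphi$ is uniformly continuous in $\varphi$. Transferring a small translation of $r$, or a small rotation of $y'$, to the kernel, we find
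\[
\sup_{|\Im\varphi|\le h'}\big\|T(\varphi)\big(1-\Pi(\varphi')\big)\big\|\longrightarrow0\qquad\text{as }\varphi'\to0,\ \varphi'\in\R .
\]
Let $A=\int\gamma(\varphi')\Pi(\varphi')\,d\varphi'$, where $\gamma$ is a centered Gaussian of integral one. If $\gamma$ is narrow enough, then $\|T(\varphi)(1-A)\|\le1/2$ for $|\Im\varphi|\le h'$. For real $\varphi$, the equation $P_bu=0$ gives
\[
\Pi(\varphi)u=-i\big[1+iT(\varphi)(1-A)\big]^{-1}\,T(\varphi)\int\gamma(\varphi'-\varphi)\,\Pi(\varphi')u\,d\varphi' .
\]
The right hand side is holomorphic and bounded for $|\Im\varphi|<h'$.
\end{pf}

\section{CASE I: analytic fields}

In this section $V$ is subject only to condition 1. On the limit paths we impose:
\begin{enumerate}
\item[4.] $b$ extends holomorphically to a strip $|\Im t|<h$, $0<h\le\infty$, and the extension is bounded in every narrower strip but unbounded in the whole strip.
\end{enumerate}
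If $h=\infty$, Liouville's theorem shows that the last requirement just says that $b$ is not constant.

\subsection{Behavior at complex times}

\begin{pro}\label{ProI}
If $b$ satisfies condition 4, every non-radiating solution for $b$ is zero.
\end{pro}

\begin{pf}
Lemma \ref{Reg} applies to time translations. By Cauchy's estimates, $\|\partial_t^nu\|_{X^\infty}\le C_{h'}\,n!\,h'^{-n}$ for every $h'<h$. By Sobolev's inequality in $t$, bounds of the same form hold pointwise in time. Hence $u(t)$ extends holomorphically to $|\Im t|<h$, with values in $L^4(B)$, and is bounded in narrower strips.

Since $b$ is real on $\R$, it is unbounded in $0<\Im t<h$. We can therefore find a point $\theta$ of this region and a frame such that
\begin{equation}\label{Far}
|\zeta\cdot b(\theta)|>\pi(S+R+1).
\end{equation}
This is an open condition on $\theta$ and on the frame. By Proposition \ref{Vanish} and the identity theorem, it is enough to show that (\ref{Far}) implies $G(\theta,\cdot)=0$.

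Fix $h'\in(\Im\theta,h)$. Choose $\varepsilon\in(0,1)$ so that the closed disc $|t-\theta|\le\varepsilon$ lies in $0<\Im t<h'$ and $|b(t)-b(\theta)|\le1$ on it. With $x=y+b(t)$ and $\sigma=\sigma(t,x)$, put
\[
F(t,\theta')=\int_B\frac{V(y)\,u(t,y)\,e^{-is\zeta\cdot x}}{(\sigma+i)^2(\sigma-\theta')}\,dy ,
\]
so that $G(\theta',s)=\int_\R F(t,\theta')\,dt$. For large $|s|$ we have $|\sigma-t|\le\varepsilon/2$ in the whole strip $0\le\Im t\le h'$.

The integral of $F(\cdot,\theta')$ over $\R+ih'$ is holomorphic in the half plane $\Im\theta'<h'-\varepsilon/2$. For $\Im\theta'<-1$ the contour can be moved to $\R$, and the integral equals $G(\theta',s)=0$. It therefore vanishes also at $\theta'=\theta$. The function $F(\cdot,\theta)$ is holomorphic in the strip outside the disc $|t-\theta|\le\varepsilon/2$. By Cauchy's theorem,
\[
G(\theta,s)=\oint_{|t-\theta|=\varepsilon}F(t,\theta)\,dt .
\]
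Thus $G(\theta,s)$ depends only on the source near the complex time $\theta$, and for large $|s|$
\begin{equation}\label{Local}
\log|G(\theta,s)|\le\Im\big(s\,\zeta\cdot b(\theta)\big)+(R+1)|s|+C .
\end{equation}
On the half of the circle $|s|=\rho$ where the first term is negative we use (\ref{Local}). On the other half we use (\ref{Hardy}). This gives
\[
\frac1{2\pi}\int_0^{2\pi}\log|G(\theta,\rho e^{i\vartheta})|\,d\vartheta\le\rho\Big(S+R+1-\frac{|\zeta\cdot b(\theta)|}{\pi}\Big)+C .
\]
By (\ref{Far}) the coefficient of $\rho$ is negative. If $G(\theta,\cdot)$ were not identically zero, the left hand side would be a finite convex function of $\log\rho$, hence at least $-C\log\rho$ for large $\rho$. This is a contradiction.
\end{pf}

\subsection{Complete ionization in the analytic case}

Theorem \ref{Crit} and Proposition \ref{ProI} give the main result of the paper.

\begin{teo}\label{CaseI}
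Let $V$ and $a$ satisfy conditions 1 and 2. If every $b\in\Omega(a)$ satisfies condition 4, the system ionizes at the free rate.
\end{teo}

\begin{cor}\label{Laser}
Let $V\in L^2(\R^3)$ be real with compact support, and let $a$ satisfy conditions 2 and 3. Suppose that, for large $t$, $a$ coincides with a bounded function whose Fourier transform has compact support. Then the system ionizes at the free rate. In particular this holds for every field
\[
\mathcal{E}(t)=\Re\sum_{j=1}^n\mathcal{E}_j\,e^{-i\omega_jt}\not\equiv0,\qquad \mathcal{E}_j\in\C^3,\quad\omega_j>0 .
\]
If such a field is periodic, there are no Floquet bound states, and the evolution over one period has purely absolutely continuous spectrum.
\end{cor}

\begin{pf}
A bounded function with compactly supported Fourier transform is entire and bounded in every horizontal strip. By Montel's theorem the same is true of every $b\in\Omega(a)$. Since $b$ is not constant, it satisfies condition 4 with $h=\infty$. For the displayed field we take $a(t)=-2\Re\sum_j\omega_j^{-2}\mathcal{E}_je^{-i\omega_jt}$, which is almost periodic and not constant.
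\end{pf}

By Proposition \ref{Nec}, if $-\Delta+V$ has an eigenvalue, condition 3 is both necessary and sufficient for (\ref{Decay}) among band-limited paths.

\section{CASE II: strong fields of arbitrary shape}

A general path has no holomorphic extension, and we use instead its bounded harmonic extension $\tilde b(\theta)$ to the upper half plane. We measure the size of the excursions by
\[
[b]=\sup_{\Im\theta>0}\ \Im\theta\,\big|\partial_{\bar\theta}\tilde b(\theta)\big| .
\]
Since $b$ is real, $[b]=0$ only if $b$ is constant. The quantity $[b]$ is unchanged by translations and dilations of time. For instance $[a_0\cos\omega t]=|a_0|/2e$ for every $\omega>0$.

\subsection{Behavior in the upper half plane}

We say that $u$ has \emph{effective range} at most $R_0>0$ in a given frame if there are $N\ge S$ and a uniformly locally integrable function $F\ge0$ such that
\begin{equation}\label{Range}
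|\Lambda_s(p)|\le e^{R_0|s|}\int F(t)\,e^{\Im(s\,\zeta\cdot b(t))}\sup_{|\sigma-t|\le N/|s|}|p(\sigma)|\,dt
\end{equation}
for all $s\neq0$ and all $p$ holomorphic and $O(\langle\sigma\rangle^{-2})$ in $|\Im\sigma|<2N/|s|$. By (\ref{Lam}), this always holds with $R_0=R$.

\begin{lem}\label{Levi}
There is an absolute constant $C_0$ with the following property. If in some frame $u$ has effective range at most $R_0$ and $G\not\equiv0$ on $D$, then for all $\Im\theta>0$
\[
\Im\theta\,\big|\zeta\cdot\partial_{\bar\theta}\tilde b(\theta)\big|\le C_0R_0 .
\]
\end{lem}

\begin{pf}
The harmonic function $\alpha=\zeta\cdot\tilde b$ is bounded and uniformly continuous in the closed upper half plane. Choose $\varepsilon\in(0,1/2)$ so that $\alpha$ varies by less than $R_0/4$ over distances at most $2\varepsilon$. For each $s$ there is a bounded holomorphic function $M$ in $\Im\sigma>-\varepsilon$ with
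\[
|M(\sigma)|=e^{-\Im(s\,\alpha(\sigma+i\varepsilon))} .
\]
For large $|s|$, Lemma \ref{Ann} applies to $(\sigma+i)^{-2}(M(\sigma)-M(\theta))/(\sigma-\theta)$, and hence
\[
M(\theta)\,G(\theta,s)=\Lambda_s\Big(\frac{M(\sigma)}{(\sigma+i)^2(\sigma-\theta)}\Big).
\]
If $|\sigma-t|\le N/|s|$ and $|s|$ is large, then $|M(\sigma)|e^{\Im(s\alpha(t))}\le e^{R_0|s|/4}$. So (\ref{Range}) gives
\begin{equation}\label{Poi}
\log|G(\theta,s)|\le\Im\big(s\,\alpha(\theta)\big)+2R_0|s|
\end{equation}
for large $|s|$, uniformly for $\theta$ in a compact subset of the upper half plane.

Fix $\theta_0$ with $\tau=\Im\theta_0>0$. On the set $\mathcal{K}=\{|\theta-\theta_0|\le\tau/2,\ 1\le|s|\le2\}$ write, for large $\rho$,
\begin{equation}\label{Psh}
\rho^{-1}\log|G(\theta,\rho s)|=\Im\big(s\,\alpha(\theta)\big)+q_\rho(\theta,s).
\end{equation}
By (\ref{Poi}), $q_\rho\le4R_0$. Since $G\not\equiv0$, the function $\log|G|$ is locally integrable. Its mean over $\{|\theta-\theta_0|\le\tau/2\}\times\{|s|=\rho\}$ is thus a finite convex function of $\log\rho$, and is at least $-C\log\rho$ for large $\rho$. The integral of $\Im(s\alpha)$ over $\mathcal{K}$ is zero, so that $\liminf_{\rho\to\infty}\int_{\mathcal{K}}q_\rho\ge0$. From $|q_\rho|\le8R_0-q_\rho$ we obtain
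\begin{equation}\label{L1}
\limsup_{\rho\to\infty}\int_{\mathcal{K}}|q_\rho|\le8R_0\,\mathrm{vol}(\mathcal{K}).
\end{equation}

The left hand side of (\ref{Psh}) is plurisubharmonic. For $|c|=1$, the real operator
\[
\mathcal{L}=(\tau\partial_\theta+c\,\partial_s)(\tau\partial_{\bar\theta}+\bar c\,\partial_{\bar s})
\]
therefore maps it to a non-negative distribution. Since $\alpha$ is harmonic,
\[
\mathcal{L}\,\Im(s\alpha)=\tau\,\Im(c\,\partial_{\bar\theta}\alpha).
\]
This is a harmonic function of $\theta$, and we choose $c$ so that its value at $\theta_0$ is $-\tau|\partial_{\bar\theta}\alpha(\theta_0)|$. We test against $\phi=\phi_1(|\theta-\theta_0|/\tau)\,\phi_2(|s|)$, where $\phi_1,\phi_2\ge0$ are fixed once and for all, so that $\phi$ is smooth, non-zero and supported in the interior of $\mathcal{K}$. The mean value property and (\ref{L1}) give
\[
\tau\,|\partial_{\bar\theta}\alpha(\theta_0)|\int\phi\le8R_0\,\mathrm{vol}(\mathcal{K})\,\sup|\mathcal{L}\phi| .
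\]
By scaling, $\mathrm{vol}(\mathcal{K})\sup|\mathcal{L}\phi|/\!\int\phi$ is bounded by an absolute constant.
\end{pf}

\subsection{Complete ionization in the strong field case}

\begin{teo}\label{CaseII}
Let $V$ and $a$ satisfy conditions 1 and 2. If $[b]>\sqrt2\,C_0R$ for all $b\in\Omega(a)$, the system ionizes at the free rate. In particular, for each path $a$ satisfying conditions 2 and 3 there is $\lambda_0$ such that the path $\lambda a$ ionizes every potential satisfying condition 1 at the free rate, as soon as $\lambda>\lambda_0R$.
\end{teo}

\begin{pf}
Let $b\in\Omega(a)$. There are $\theta$ and a frame with $\Im\theta\,|\zeta\cdot\partial_{\bar\theta}\tilde b(\theta)|>C_0R$, and this inequality persists for nearby frames. For these frames $G=0$ by Lemma \ref{Levi}. Proposition \ref{Vanish} and Theorem \ref{Crit} give the first statement.

By Poisson's formula, $b\mapsto[b]$ is a supremum of continuous functions on the compact set $\Omega(a)$. It therefore attains its minimum, which is positive under condition 3. The second statement follows from $[\lambda b]=\lambda[b]$.
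\end{pf}

The threshold on the excursion depends neither on the depth of the potential nor on the time scale of the path.

\section{CASE III: weak fields of arbitrary shape}

We finally remove every restriction on the size of the path, at the price of an assumption on the angular dependence of the potential:
\begin{enumerate}
\item[5.] for every axis through the origin, $\varphi\mapsto V\circ O_\varphi$ extends to an entire function with values in $L^2(B)$.
\end{enumerate}
No radial regularity is required. Condition 5 holds for all central potentials, and for all finite sums of radial functions times spherical harmonics.

\subsection{Behavior under complex rotations}

\begin{pro}\label{Shrink}
Under condition 5, a non-radiating solution has effective range at most $R_0$ for every $R_0>0$ and in every frame.
\end{pro}

\begin{pf}
Take the rotations about the axis $e\times e'$, so that
\[
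\zeta\cdot O_\varphi y=e^{i\varphi}\,\zeta\cdot y,\qquad \eta\cdot O_\varphi y=e^{-i\varphi}\,\eta\cdot y .
\]
Both $b_\varphi$ and $V_\varphi$ are entire and periodic in $\varphi$. By Lemma \ref{Reg}, $u_\varphi=\Pi(\varphi)u$ is entire. For real $\varphi$, the change of variables $x=b(t)+O_\varphi y$ in (\ref{Lam}) gives
\[
\Lambda_s(p)=\int\!\!\int_B V_\varphi u_\varphi\;e^{-is\zeta\cdot b(t)-ise^{i\varphi}\zeta\cdot y}\;p\Big(t-\frac{\eta\cdot b(t)+e^{-i\varphi}\eta\cdot y}{2s}\Big)dy\,dt .
\]
Let $\ell>0$ and $N=Se^{\ell+1}$, and let $p$ be as in (\ref{Range}). The right hand side is holomorphic for $-1<\Im\varphi<\ell+1$. It is constant on the real axis, hence constant throughout. Its value at $\varphi=i\ell$ gives (\ref{Range}) with $R_0=Re^{-\ell}$ and $F(t)=\|V_{i\ell}\,u_{i\ell}(t)\|_1$.
\end{pf}

\subsection{Complete ionization for arbitrary paths}

\begin{teo}\label{CaseIII}
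Let $V$ satisfy conditions 1 and 5, and let $a$ be bounded and Lipschitz continuous. If $a$ does not come to rest, the system ionizes at the free rate. The converse holds whenever $-\Delta+V$ has an eigenvalue.
\end{teo}

\begin{pf}
Each $b\in\Omega(a)$ is non-constant, so there is $\theta$ such that $\zeta\cdot\partial_{\bar\theta}\tilde b(\theta)\ne0$ for a non-empty open set of frames. For these frames $G=0$, by Lemma \ref{Levi} and Proposition \ref{Shrink}. We conclude with Proposition \ref{Vanish} and Theorem \ref{Crit}. The converse is Proposition \ref{Nec}.
\end{pf}

\begin{cor}\label{Generic}
Let $a$ satisfy conditions 2 and 3. The system ionizes at the free rate for all $V$ in an open dense subset of the real space $L^1(\R^3)\cap L^2(\R^3)$.
\end{cor}

\begin{pf}
Real polynomials restricted to balls centered at the origin are dense and satisfy conditions 1 and 5. We have just verified the hypothesis of Theorem \ref{Crit} for them. That theorem gives the conclusion in a neighborhood of each.
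\end{pf}

\section{Conclusions and Perspectives}

In three dimensions no potential of finite range can hold a particle against a monochromatic field, or against any finite superposition of such fields. There are no exceptional amplitudes, frequencies or polarizations, and no genericity condition is needed. Threshold resonances, which would slow down the decay, are excluded together with the Floquet bound states.

Three questions remain open. First, our three cases do not cover a path with small excursions whose limit paths violate condition 4, when the potential violates condition 5. We expect ionization in this situation too, but we have only the generic statement of Corollary \ref{Generic}.

Second, compact support is essential in the definition of $G$. Potentials with tails are reached only through the stability statement in Theorem \ref{Crit}, and long range potentials are not treated. We do not know whether some rapidly decaying potential has a Floquet bound state in a monochromatic field.

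Third, the constant in (\ref{Decay}) is obtained by compactness. A quantitative form of Propositions \ref{Vanish} and \ref{ProI} would be a step towards explicit lower bounds on the ionization rate outside the perturbative regime.

\end{document}
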